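\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,slashed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bbH}{\mathbb H}
\newcommand{\calE}{\mathcal E}
\newcommand{\calB}{\mathcal B}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\pt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Spontaneous symmetry breaking in the $\phi^4$ model]
{Spontaneous symmetry breaking in the $\phi^4$ model\\ under compactly supported perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-zero, compactly supported, finite energy perturbation of the unstable state $\phi=0$ of the $\phi^4$ wave equation drives the field to its vacuum manifold throughout the forward light cone. The mean energy density in the interior of the cone decays at a polynomial rate, and the released energy travels in a thin shell at the speed of light. This holds in one, two and three space dimensions, for any number of components, and with no condition on the size, sign or symmetry of the data. It is a Hamiltonian counterpart of the hair-trigger effect for reaction-diffusion equations. For one-dimensional or radial data that vanish like a power at the edge of their support, we also determine the position of the front and its universal profile. The proof combines a rigidity theorem for square integrable solutions, monotone energies on hyperboloids, and a constancy property of the pressure.
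\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $\phi^4$ model}

The $\phi^4$ model with $N\geq1$ components describes fields $\phi\colon\R^{1+d}\to\R^N$ through the action
\[
 \iint_{\R^{1+d}}\Bigl(\frac12|\pt\phi|^2-\frac12|\nabla\phi|^2-W(\phi)\Bigr)\ud x\ud t,
 \qquad W(\phi):=\frac14\bigl(1-|\phi|^2\bigr)^2 .
\]
The corresponding field equation is
\begin{equation}\label{eq:phi4}
 (\pt^2-\Delta)\phi=\phi-|\phi|^2\phi .
\end{equation}
It is invariant under the Poincar\'e group and under the action of $O(N)$ on the values of $\phi$. The energy density and the conserved energy, measured relative to the state $\phi=0$, are
\[
 e:=\frac12|\pt\phi|^2+\frac12|\nabla\phi|^2+W(\phi),\qquad
 E:=\int_{\R^d}\Bigl(e-\frac14\Bigr)\ud x .
\]

This model is the basic example of spontaneous symmetry breaking in field theory and cosmology \cite{Gold,Kib}. The symmetric state $\phi=0$ is a local maximum of $W$. The vacua, at which $e=0$, form the sphere $|\phi|=1$. The linearization at $\phi=0$ is a Klein-Gordon equation with negative squared mass, and its modes with $|\xi|<1$ grow like $e^{t\sqrt{1-|\xi|^2}}$. This is known as the tachyonic instability.

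\medskip

For $1\leq d\leq3$, all data in $H^1\times L^2$ launch global solutions. In this paper we study the nonlinear stage of the instability. The question is whether every localized disturbance of the symmetric state sends the field to the vacuum manifold, and how fast the broken phase spreads. The linear instability does not decide this, for two reasons.
\begin{itemize}
 \item There are infinite-dimensional families of finite energy solutions that converge to $\phi=0$, see Remark~\ref{rem:sharp}. One has to show that none of them is compactly supported, and no comparison principle is available.
 \item The equation is conservative and reversible, so a solution that leaves $\phi=0$ need not settle down. Indeed, for every unit vector $\nu\in\R^N$ there is the homogeneous solution $Q(t)\nu$ with
 \begin{equation}\label{eq:Q}
  Q(t):=\sqrt2\,\sech(t).
 \end{equation}
 It emerges from the symmetric state, overshoots the vacuum manifold, and returns.
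\end{itemize}

\subsection{Previous results}

The invasion of unstable states is best understood for parabolic equations, beginning with Kolmogorov-Petrovskii-Piskunov \cite{KPP}. For a class of equations containing $\pt u-\Delta u=u-u^3$, Aronson-Weinberger \cite{AW} proved that every non-zero, compactly supported datum with $0\leq u\leq1$ converges to $1$ on a linearly expanding ball. The absence of any threshold is called the hair-trigger effect. Bramson \cite{Bram} found the logarithmic delay of the front. Without a comparison principle, the selection of invasion fronts is the subject of the marginal stability conjecture. We refer to van Saarloos \cite{vS} for a survey, and to Avery-Scheel \cite{AS} for a proof for open classes of data in parabolic equations. Fronts of damped wave equations were studied by Gallay-Raugel \cite{GR}, Gallay-Joly \cite{GJ}, and Bouin-Calvez-Nadin \cite{BCN}. All of these works use dissipation.

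\medskip

For conservative equations, the detailed descriptions known to us rely on complete integrability. Manakov \cite{Man} studied pulses that enter an inverted two-level medium, a problem closely related to the sine-Gordon equation near its unstable equilibrium. Rigorous asymptotics for the underlying Maxwell-Bloch system were obtained by Li-Miller \cite{LM} and Kotlyarov-Minakov \cite{KM}. These are the closest antecedents of Theorem~\ref{thm:front} below. In particular, they show that the behavior near the light cone is determined by the leading edge of the input. Biondini-Mantzavinos \cite{BM} analyzed the nonlinear stage of the modulational instability for the cubic Schr\"odinger equation.

\medskip

Aharonov-Komar-Susskind \cite{AKS} discussed the linear tachyonic equation, for which the group velocity exceeds the speed of light although supports propagate causally. The tension between these two facts underlies Section~\ref{sec:rigid}. The nonlinear problem has been studied by simulations and formal arguments under the name of tachyonic preheating, see Felder et al.\ \cite{FGB} and Felder-Kofman-Linde \cite{FKL}. For a metastable state, Coleman \cite{Col} described a Lorentz invariant expanding bubble whose wall takes up the released energy. The rigorous theory of the long-time dynamics of such models has concentrated on the broken phase. Examples are the works of Kowalczyk-Martel-Mu\~noz \cite{KMM} and Chen-Li-Yang \cite{CLY} on kinks and the work of Jerrard \cite{Jer} on the motion of defects. We are not aware of an earlier proof of a hair-trigger effect for \eqref{eq:phi4} in any dimension.

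\subsection{Main results}

Our first theorem answers the above question for all compactly supported data. We write $\omega_d$ for the volume of the unit ball in $\R^d$.

\begin{theorem}\label{thm:main}
Let $1\leq d\leq3$. There exists $\kappa=\kappa(d)\in(0,1)$ with the following property. Let $N\geq1$, and let $(\phi_0,\phi_1)\in H^1\times L^2(\R^d;\R^N)$ be supported in $\{|x|\leq R\}$ and not identically zero. Then the solution to \eqref{eq:phi4} with $(\phi,\pt\phi)|_{t=0}=(\phi_0,\phi_1)$ satisfies
\begin{equation}\label{eq:main}
 \int_{|x|\leq t-t^{1-\kappa}}\Bigl(|\pt\phi|^2+|\nabla\phi|^2+\bigl(1-|\phi|^2\bigr)^2\Bigr)\ud x\leq Ct^{d-\kappa},\qquad t\geq1,
\end{equation}
where $C$ depends on the data. Moreover, for $t\geq1$,
\begin{align}
 \int_{|x|\leq t+R}\bigl|1-|\phi|^2\bigr|\ud x&\leq Ct^{d-\frac\kappa2},\label{eq:L1}\\
 \biggl|\int_{t-t^{1-\kappa}\leq|x|\leq t+R}e\ud x-\frac{\omega_d}{4}t^d\biggr|&\leq Ct^{d-\kappa}.\label{eq:shell}
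\end{align}
\end{theorem}

Since $\phi$ vanishes for $|x|>t+R$, it follows from \eqref{eq:L1} that $|\phi(t,t\,\cdot)|^2$ converges in $L^1(\R^d)$ to the indicator function of the unit ball. Thus the broken phase spreads at exactly the speed of light.

Our second theorem describes the leading edge of the shell. Here $r=x$ if $d=1$ and $r=|x|$ if $d=2,3$.

\begin{theorem}\label{thm:front}
In the setting of Theorem~\ref{thm:main}, assume that $d=1$ or that the data are radial. Suppose that for some $\alpha\geq1$ and $a_0,a_1\in\R^N$ with $a:=a_0+a_1\neq0$,
\[
 \phi_0(R-u)=(a_0+o(1))\,u^\alpha,\qquad \phi_1(R-u)=(\alpha a_1+o(1))\,u^{\alpha-1}\qquad\text{as }u\downarrow0 .
\]
Set $\beta:=\alpha+\frac{d-1}2$ and
\[
 \ell(t):=\beta\log t-\Bigl(\alpha-\frac12\Bigr)\log(\beta\log t)+\log\frac{8\sqrt\pi}{|a|\,R^{\frac{d-1}2}\,\Gamma(\alpha+1)} .
\]
Then for every $z_0\in\R$,
\begin{equation}\label{eq:front}
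 \lim_{t\to\infty}\ \sup_{-\ell(t)\leq z\leq z_0}\ \biggl|\phi\Bigl(t,\;r=t+R-\frac{(\ell(t)+z)^2}{2t}\Bigr)-\sqrt2\,\sech(z)\frac a{|a|}\biggr|=0 .
\end{equation}
\end{theorem}

The front is therefore a highly boosted copy of \eqref{eq:Q}. It trails the light cone by the distance $(1+o(1))\beta^2(\log t)^2/(2t)$. Unlike Bramson's delay, this distance tends to zero.

\begin{remark}\label{rem:sharp}
(i) Theorem~\ref{thm:main} fails for general finite energy data. Let $f\neq0$ be real with $\hat f\in C_c^\infty(\{|\xi|<\frac12\})$, and let $\phi_L$ be the linear solution with $\hat\phi_L=e^{-t\sqrt{1-|\xi|^2}}\hat f$. Then $\|\phi_L\|_{L^2}\geq e^{-t}\|f\|_{L^2}$ and $\|\phi_L\|_{H^1}\lesssim e^{-\sqrt3t/2}$. The linear flow has norm at most $e^{|t|}$ on $H^1\times L^2$. Duhamel's formula from $t=\infty$ is therefore a contraction for large times on functions of the form $\phi_L+O(e^{-2t})$. Its fixed point is a non-zero solution that converges to $0$.

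(ii) The convergence $|\phi|\to1$ need not be uniform, and the bound $t^{d-\kappa}$ in \eqref{eq:main} cannot be improved beyond $t^{d-1}$. Indeed, data that are odd in $x_1$ give solutions that vanish on $\{x_1=0\}$. Every unit segment orthogonal to this hyperplane and starting on it carries a fixed positive amount of energy.

(iii) We do not obtain the optimal value of $\kappa$, and we do not determine which vacua are selected in the interior of the cone.
\end{remark}

\subsection{Proof ideas and overview}

We foliate the interior of a light cone by the hyperboloids $t^2-|x|^2=\tau^2$, as in Klainerman \cite{Kl}. In these coordinates \eqref{eq:phi4} becomes a wave equation on an expanding hyperbolic space, with the friction term $\frac d\tau\partial_\tau\phi$. The energy per unit comoving volume is then non-increasing. It remains so after the insertion of an integrable exponential weight. Weighted energies play a comparable role for dissipative fronts in Risler \cite{Ris} and Gallay-Joly \cite{GJ}. The proof of Theorem~\ref{thm:main} has three steps.

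In Section~\ref{sec:rigid} we show that a compactly supported solution which is square integrable in space-time vanishes identically. The conformal identities of Morawetz \cite{Mor} and Strauss \cite{Str} force such a solution to have zero energy and to decay like $t^{-5/4}$ in $L^2$. We then use that its Fourier transform is entire, an idea that Bourgain \cite{Bour} employed for unique continuation. The modes $|\xi|>1$ at time $T$ are of cubic size. Analyticity bounds the modes $|\xi|<1$ by the former, with the loss $e^{T\sqrt{1-|\xi|^2}}$. This loss is exactly compensated by the linear decay between the times $T$ and $2T$. Doubling the time thus cubes the size of the solution, which is faster than any non-zero solution can decay.

In Subsection~\ref{subsec:sign} we show that a solution whose hyperboloidal energy never falls below that of the symmetric state is square integrable in space-time. By the first step, the energy of every non-zero solution does fall below this level.

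In Subsection~\ref{subsec:decay} we conclude that the weighted energy decays polynomially. Where little energy is dissipated, the field lies mostly near $\phi=0$ or near $|\phi|=1$. The two phases have different pressures, and conservation of momentum prevents them from coexisting. We make this quantitative by means of a version of Allard's constancy lemma \cite{All}.

Section~\ref{sec:pointwise} contains the comparison with the linear flow near the light cone that is needed for Theorem~\ref{thm:front}. Both theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

Throughout, $1\leq d\leq3$. The notation $X\lesssim Y$ means $X\leq CY$, and $X\simeq Y$ means $X\lesssim Y\lesssim X$. Constants may depend on the solution unless stated otherwise. We abbreviate $\|\cdot\|_p=\|\cdot\|_{L^p(\R^d)}$ and denote by $\hat f$ the unitary Fourier transform in $x$. The angular part of the gradient is $\slashed\nabla$, with $\slashed\nabla=0$ if $d=1$. In Sections~\ref{sec:prelim}--\ref{sec:energy} we write $r=|x|$.

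We recall the standard Cauchy theory, see \cite{Jor,SS}. The nonlinearity is locally Lipschitz from $H^1$ to $L^2$. The quantity $E+\|\phi\|_2^2$ controls the $H^1\times L^2$ norm and grows at most like $e^{2|t|}$. Hence solutions are global and depend continuously on the data. Their supports propagate with speed at most one, and smooth data give smooth solutions. When the data are mollified, the nonlinearities converge in $L^1_{t,\mathrm{loc}}L^2_x$. By the linear energy inequality, the solutions then converge in the energy norm on compact pieces of spacelike hypersurfaces. Accordingly, we derive all identities for smooth solutions, and they extend to finite energy solutions by approximation.

\subsection{Auxiliary estimates}

The following three lemmas are essentially known, and we include their short proofs. The first is a Sobolev inequality of the kind used together with the conformal energy by Ginibre-Velo \cite{GV}.

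\begin{lemma}\label{lem:sob}
For all $f\in H^1(\R^d;\R^N)$,
\[
 \|f\|_6^3\lesssim\|f\|_{H^1}\bigl(\|f\|_2^2+\|\slashed\nabla f\|_2^2+\|\nabla f\|_{L^2(|x|\leq1)}^2\bigr).
\]
\end{lemma}

\begin{proof}
On the unit ball this follows from the Sobolev embedding. The spheres $S_r=\{|x|=r\}$ have dimension at most two, so $\|g\|_{L^2(S_r)}\lesssim\|g\|_{L^1(S_r)}+\|\slashed\nabla g\|_{L^1(S_r)}$ uniformly for $r\geq1$. With $g=|f|^3$ we obtain
\[
 \int_{S_r}|f|^6\lesssim\int_{S_r}|f|^4\,\int_{S_r}\bigl(|f|^2+|\slashed\nabla f|^2\bigr).
\]
Integration along rays gives $\int_{S_r}|f|^4\leq4\|f\|_{L^6(|x|\geq1)}^3\|\nabla f\|_2$. We insert this bound, integrate over $r\geq1$, and divide by $\|f\|_{L^6(|x|\geq1)}^3$.
\end{proof}

The second lemma is a classical inequality for entire functions, see \cite{Koo}.

\begin{lemma}\label{lem:entire}
Let $f$ be entire with $|f(z)|\leq Ce^{T|\operatorname{Im}z|}$. If $|f|\leq M$ on $\R\setminus(-1,1)$, then $|f(k)|\leq Me^{T\sqrt{1-k^2}}$ for $-1<k<1$.
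\end{lemma}

\begin{proof}
Let $\Omega$ be the plane slit along $\R\setminus(-1,1)$. The principal branch of $\lambda(z)=\sqrt{1-z^2}$ is holomorphic on $\Omega$ and satisfies
\[
 2(\operatorname{Re}\lambda)^2=|1-z^2|+\operatorname{Re}(1-z^2)\geq|z|^2-\operatorname{Re}z^2=2(\operatorname{Im}z)^2 .
\]
Thus $fe^{-T\lambda}$ is bounded on $\Omega$, with boundary values of modulus at most $M$. The Phragm\'en-Lindel\"of principle gives the claim.
\end{proof}

The third lemma is a version of the strong constancy lemma of Allard \cite{All}, see also De Philippis-Rindler \cite{DPR}.

\begin{lemma}\label{lem:const}
Let $\calB\subset\R^{1+d}$ be a Euclidean ball, and let $\calB'$ be the concentric ball with a quarter of its radius. Let $0\leq\chi\in C_c^\infty(\calB')$ be radial about the center with $\int\chi=1$. Suppose that $w,S_{ij}\in L^1(\calB)$ satisfy $\partial_iw=\sum_j\partial_jS_{ij}$ for $0\leq i\leq d$. Then for all $\lambda>0$,
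\[
 \Bigl|\Bigl\{X\in\calB':\Bigl|w(X)-\int w\chi\Bigr|>\lambda\Bigr\}\Bigr|\leq\frac{C(\calB,\chi)}\lambda\|S\|_{L^1(\calB)} .
\]
\end{lemma}

\begin{proof}
We may take $\calB=B_4$ and $\calB'=B_1$, centered at the origin. By mollification we may assume that $w$ and $S$ are smooth on $B_{7/2}$. Fix $\zeta\in C_c^\infty(B_{7/2})$ with $\zeta=1$ on $B_3$, and set $g:=\sum_{i,j}\partial_i\partial_j\Delta^{-1}(\zeta S_{ij})$, where $\Delta$ is the Laplacian of $\R^{1+d}$. Then $w-g$ is harmonic on $B_3$, so that
\[
 w-g=w*\chi-g*\chi\qquad\text{on }B_1 .
\]
Since $\partial_i\partial_j\Delta^{-1}\chi$ is bounded, $|g*\chi|\lesssim\|S\|_{L^1}$. The hypothesis gives $|\nabla(w*\chi)|\lesssim\|S\|_{L^1}$ on $B_1$. Hence $|w-g-\int w\chi|\lesssim\|S\|_{L^1}$ on $B_1$. It remains to apply the weak type $(1,1)$ bound for singular integrals \cite{Stein}, which states that $|\{|g|>\lambda\}|\lesssim\lambda^{-1}\|\zeta S\|_{L^1}$.
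\end{proof}

\section{Setting up the analysis}\label{sec:setup}

In Sections~\ref{sec:setup}--\ref{sec:energy} we translate time so that the data are posed at $t_0:=R+2$. Then
\begin{equation}\label{eq:supp}
 \phi(t,x)=0\qquad\text{for }t\geq t_0,\quad|x|\geq t-1 .
\end{equation}

\subsection{Conservation laws}

With $J_i:=\pt\phi\cdot\partial_i\phi$, the local conservation laws for energy and momentum read
\begin{equation}\label{eq:cons}
 \pt e=\Div J,\qquad
 \pt J_i=\sum_{j=1}^d\partial_j(\partial_i\phi\cdot\partial_j\phi)+\partial_i\Bigl(\frac12|\pt\phi|^2-\frac12|\nabla\phi|^2-W(\phi)\Bigr).
\end{equation}
Solving for the derivatives of $W(\phi)$, we can write them in the form
\begin{equation}\label{eq:pressure}
 \nabla_{t,x}\bigl(W(\phi)\bigr)=\Div_{t,x}S,\qquad|S|\leq C(d)\,|\nabla_{t,x}\phi|^2 .
\end{equation}
We will also use the dilation and conformal identities. Both are encoded in the function
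\[
 Z(t):=\int\bigl(r^2-t^2\bigr)\Bigl(e-\frac14\Bigr)\ud x-\frac{d-1}2\,n(t)^2,\qquad n(t):=\|\phi(t)\|_2 .
\]

\begin{lemma}
We have
\begin{equation}\label{eq:Z}
 Z''=2n^2-\frac{3-d}2\|\phi\|_4^4
\end{equation}
and
\begin{equation}\label{eq:conf}
 Z-tZ'=\int\Bigl((t^2+r^2)\Bigl(e-\frac14\Bigr)+2t\,x\cdot J+(d-1)t\,\phi\cdot\pt\phi\Bigr)\ud x-\frac{d-1}2n^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cons}, $Z'=-2\int x\cdot J-2tE-(d-1)\int\phi\cdot\pt\phi$. This gives \eqref{eq:conf}. With $F:=\frac14-W=\frac12|\phi|^2-\frac14|\phi|^4$, we further have
\begin{align*}
 -2\frac{\mathrm d}{\mathrm dt}\int x\cdot J&=d\|\pt\phi\|_2^2+(2-d)\|\nabla\phi\|_2^2+2d\int F,\\
 \frac{\mathrm d}{\mathrm dt}\int\phi\cdot\pt\phi&=\|\pt\phi\|_2^2-\|\nabla\phi\|_2^2+n^2-\|\phi\|_4^4 .
\end{align*}
Since $2E=\|\pt\phi\|_2^2+\|\nabla\phi\|_2^2-2\int F$, it follows that $Z''=2(d+1)\int F-(d-1)(n^2-\|\phi\|_4^4)$. This is \eqref{eq:Z}.
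\end{proof}

\subsection{The equation on hyperboloids}

Let $\bbH^d=\{t^2-|x|^2=1,\ t>0\}$ be equipped with its hyperbolic metric and volume $\mathrm dy$. In the forward light cone we write $(t,x)=\tau y$ with $y\in\bbH^d$, so that $\mathrm dt\ud x=\tau^d\ud\tau\ud y$. We only consider $\tau\geq t_0$. By \eqref{eq:supp} we have $t\leq\tau^2$ on the support of $\phi$. In particular, $\phi(\tau,\cdot)$ has compact support in $\bbH^d$. Equation \eqref{eq:phi4} becomes
\begin{equation}\label{eq:hyp}
 \partial_\tau^2\phi+\frac d\tau\partial_\tau\phi-\frac1{\tau^2}\Delta_{\bbH}\phi=\phi-|\phi|^2\phi .
\end{equation}
We set
\[
 D:=\tau^{-1}\nabla_{\bbH},\qquad\varrho:=\frac12|\partial_\tau\phi|^2+\frac12|D\phi|^2+W(\phi).
\]
Multiplication of \eqref{eq:hyp} by $\partial_\tau\phi$ yields
\begin{equation}\label{eq:rho}
 \tau\partial_\tau\varrho=-d|\partial_\tau\phi|^2-|D\phi|^2+\Div_{\bbH}\bigl(\partial_\tau\phi\cdot D\phi\bigr).
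\end{equation}

We first integrate without a weight. Define
\[
 (m,q,k_1,k_2)(\tau):=\tau^d\int_{\bbH^d}\bigl(|\phi|^2,\ |\phi|^4,\ |\partial_\tau\phi|^2,\ |D\phi|^2\bigr)\ud y
\]
and
\begin{equation}\label{eq:epsdef}
 \eps(\tau):=\tau^d\int_{\bbH^d}\Bigl(\varrho-\frac14\Bigr)\ud y=\frac12(k_1+k_2-m)+\frac14q .
\end{equation}

\begin{lemma}
We have
\begin{align}
 \tau\eps'&=d\eps-dk_1-k_2,\label{eq:eps}\\
 \tfrac12m''&=k_1-k_2+m-q+\mathcal R,\label{eq:vir}
\end{align}
where
\begin{equation}\label{eq:err}
 |m'|\leq2\sqrt{mk_1}+\frac d\tau m,\qquad|\mathcal R|\lesssim\frac{\sqrt{mk_1}}\tau+\frac m{\tau^2} .
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{eq:eps} is the integral of \eqref{eq:rho}. Next, $\frac12m'=\tau^d\int\phi\cdot\partial_\tau\phi\ud y+\frac d{2\tau}m$. By \eqref{eq:hyp}, the first term on the right has derivative $k_1-k_2+m-q$. This proves \eqref{eq:vir} and \eqref{eq:err} with $\mathcal R=(\frac d{2\tau}m)'$.
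\end{proof}

Now fix $y_0\in\bbH^d$ and let $h(y):=c_de^{-d\,\dist(y,y_0)}$. Hyperbolic spheres of radius $\eta$ have area proportional to $\sinh^{d-1}\eta$, so we can choose $c_d$ such that $\int h\ud y=1$. The weighted energy
\[
 \calE(\tau):=\int_{\bbH^d}h\,\varrho\ud y
\]
equals $\frac14$ for the symmetric state and $0$ for the vacua.

\begin{lemma}\label{lem:mono}
For every $y_0\in\bbH^d$,
\[
 \tau\calE'(\tau)\leq-\frac16\int_{\bbH^d}h\bigl(|\partial_\tau\phi|^2+|D\phi|^2\bigr)\ud y .
\]
\end{lemma}

\begin{proof}
We integrate \eqref{eq:rho} against $h$ and use $|\nabla_{\bbH}h|\leq dh$. The claim then follows from the inequality $dX^2+Y^2-dXY\geq\frac16(X^2+Y^2)$. The latter holds because $4(d-\frac16)\frac56\geq d^2$ for $d=1,2,3$.
\end{proof}

\section{Rigidity of square integrable solutions}\label{sec:rigid}

This section is devoted to the following result.

\begin{proposition}\label{prop:rigid}
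Let $\phi$ be a finite energy solution to \eqref{eq:phi4} that satisfies \eqref{eq:supp}. If $\int_{t_0}^\infty n(t)^2\ud t<\infty$, then $\phi\equiv0$.
\end{proposition}

We assume its hypotheses throughout the section and write $g:=|\phi|^2\phi$. Energy conservation reads
\begin{equation}\label{eq:energy}
 \|\pt\phi\|_2^2+\|\nabla\phi\|_2^2+\frac12\|\phi\|_4^4=2E+n^2 .
\end{equation}

\subsection{Vanishing of the energy}

\begin{lemma}\label{lem:integ}
We have $n(t)\to0$ as $t\to\infty$, the solution is bounded in $H^1\times L^2$, and
\[
 \int_{t_0}^\infty\bigl(\|g\|_1+\|g\|_2\bigr)\ud t<\infty .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, $|n'|\leq(2E+n^2)^{1/2}$. Hence $\min\{n,1\}$ is Lipschitz and square integrable, and it tends to zero. The bound in $H^1\times L^2$ now follows from \eqref{eq:energy}.

For $d\leq2$ we have $\|\phi\|_4^4\lesssim n^2\|\phi\|_{H^1}^2$. Thus \eqref{eq:Z} gives $|Z''|\lesssim n^2$ in all three dimensions. Since $(Z-tZ')'=-tZ''$, we obtain
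\[
 |Z-tZ'|\lesssim1+\int_{t_0}^ts\,n(s)^2\ud s .
\]
In \eqref{eq:conf} we use $W-\frac14\geq-\frac12|\phi|^2$, the support condition \eqref{eq:supp}, and
\[
 \frac{t^2+r^2}2\bigl(|\pt\phi|^2+|\nabla\phi|^2\bigr)+2t\,x\cdot J\geq\frac{(t-r)^2}2|\partial_r\phi|^2+\frac{t^2}2|\slashed\nabla\phi|^2 .
\]
As $t\geq2$, this leads to
\[
 \|\slashed\nabla\phi\|_2^2+\|\nabla\phi\|_{L^2(|x|\leq1)}^2\lesssim\frac1{t^2}+\frac1{t^2}\int_{t_0}^ts\,n(s)^2\ud s+n(t)^2+\frac{n(t)}t .
\]
Each term on the right is integrable on $[t_0,\infty)$, the second one by Fubini's theorem. Lemma~\ref{lem:sob} shows that $\|g\|_2=\|\phi\|_6^3$ is integrable. Finally, $\|g\|_1\leq n^{3/2}\|\phi\|_6^{3/2}\leq n^3+\|g\|_2$.
\end{proof}

\begin{lemma}\label{lem:duhamel}
For $|\xi|>1$ and $\omega=\sqrt{|\xi|^2-1}$ we have
\begin{equation}\label{eq:duhamel}
 \hat\phi(t,\xi)=-\int_t^\infty\frac{\sin(\omega(s-t))}\omega\,\hat g(s,\xi)\ud s .
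\end{equation}
Moreover, $E=0$.
\end{lemma}

\begin{proof}
The Fourier transform solves
\begin{equation}\label{eq:ode}
 \pt^2\hat\phi+(|\xi|^2-1)\hat\phi=-\hat g .
\end{equation}
By Lemma~\ref{lem:integ}, the right-hand side of \eqref{eq:duhamel} is a solution to \eqref{eq:ode} that tends to zero. It differs from $\hat\phi$ by $c_+(\xi)e^{i\omega t}+c_-(\xi)e^{-i\omega t}$. For almost every $\xi$ the function $\hat\phi(\cdot,\xi)$ is square integrable in time, which forces $c_\pm(\xi)=0$. Both sides of \eqref{eq:duhamel} are continuous in $\xi$, so the identity holds for all $|\xi|>1$.

Let $\Pi$ be the Fourier projection onto $\{|\xi|\leq2\}$. By \eqref{eq:duhamel} and its time derivative, the norm of $(1-\Pi)(\phi,\pt\phi)$ in $H^1\times L^2$ is $O(\int_t^\infty\|g\|_2\ud s)$, which tends to zero. Also $\|\Pi\phi\|_{H^1}\lesssim n\to0$. Since $\Pi\pt^2\phi$ is bounded in $L^2$ by \eqref{eq:ode}, Taylor's formula gives $\|\Pi\pt\phi\|_2\to0$. Thus $(\phi,\pt\phi)\to0$ in $H^1\times L^2$, and $E=0$.
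\end{proof}

From $E=0$, \eqref{eq:energy} and the Sobolev embedding we infer that
\begin{equation}\label{eq:zero}
 |n'|\leq n,\qquad\|\phi\|_4^4\lesssim n^4,\qquad\|g\|_1+\|g\|_2\lesssim n^3 .
\end{equation}
If $n$ vanishes at some time, then $\phi\equiv0$ by \eqref{eq:energy} and uniqueness. We may therefore assume for the rest of the section that
\begin{equation}\label{eq:lower}
 n(t)\geq n(t_0)e^{-(t-t_0)}>0 .
\end{equation}

\subsection{Decay estimates}

\begin{lemma}\label{lem:poly}
We have $n(t)\lesssim t^{-5/4}$.
\end{lemma}

\begin{proof}
The function $e-\frac14+\frac12|\phi|^2$ is non-negative. Since $E=0$, its integral is $\frac12n^2$, which is also the integral of $\frac12|\phi|^2$. By \eqref{eq:supp}, the second moments of both functions lie in $[0,\frac12(t-1)^2n^2]$. Consequently,
\[
 |Z|\leq\frac12\bigl((t-1)^2+d-1\bigr)n^2\leq\frac12t^2n^2 .
\]
In view of \eqref{eq:Z}, \eqref{eq:zero} and $n\to0$, we have for all large $t$ that
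\begin{equation}\label{eq:euler}
 Z''\geq\frac{15}8n^2\geq\frac{15}{4t^2}|Z| .
\end{equation}
Thus $Z$ is eventually strictly convex, and hence eventually of one sign. The equation $Y''+\frac{15}{4t^2}Y=0$ has the oscillating solution $t^{1/2}\sin(\sqrt{7/2}\log t)$. By Sturm's comparison theorem, $-Z$ cannot be eventually positive. Therefore $Z>0$ for large $t$.

The function $Y:=t^{3/2}Z$ satisfies
\[
 (t^{-3}Y')'=t^{-3/2}\Bigl(Z''-\frac{15}{4t^2}Z\Bigr)\geq0 .
\]
If $Y'>0$ at some large time, then $Y\gtrsim t^4$ and $Z\gtrsim t^{5/2}$. This contradicts $Z\leq t^2n^2$. Hence $Y$ is eventually non-increasing, and $0<Z\lesssim t^{-3/2}$. By convexity, $Z'\leq0$ and
\[
 \int_t^\infty n^2\ud s\leq-Z'(t)\leq\frac2tZ(t/2)\lesssim t^{-5/2}
\]
for large $t$. Since $n\geq e^{-1}n(t)$ on $[t,t+1]$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
For $T\geq t_0$ set $\mu(T):=\sup_{t\geq T}t\,n(t)$. By Lemma~\ref{lem:poly}, $\mu(T)\to0$. By \eqref{eq:zero},
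\[
 M(T):=\int_T^\infty s\bigl(\|g\|_1+\|g\|_2\bigr)\ud s\lesssim\frac{\mu(T)^3}T .
\]
Since $|\sin(\omega(s-t))|\leq\omega s$, formula \eqref{eq:duhamel} gives
\begin{equation}\label{eq:high}
 \|\hat\phi(t)\|_{L^2(|\xi|\geq1)}+\|\hat\phi(t)\|_{L^\infty(|\xi|\geq1)}\lesssim M(T),\qquad t\geq T .
\end{equation}

Now let $|\xi|<1$ and $\lambda=\sqrt{1-|\xi|^2}$. The function $\phi(T)$ is supported in $\{|x|\leq T\}$. We apply Lemma~\ref{lem:entire} to each component of $\hat\phi(T)$ on a line through the origin containing $\xi$. Together with \eqref{eq:high}, this yields
\begin{equation}\label{eq:low}
 |\hat\phi(T,\xi)|\lesssim e^{\lambda T}M(T).
\end{equation}
By \eqref{eq:ode}, the function $f:=\pt\hat\phi+\lambda\hat\phi$ solves $\pt f-\lambda f=-\hat g$. By \eqref{eq:supp} and Lemma~\ref{lem:integ}, it is $O(t^{d/2})$. Therefore $f(t)=\int_t^\infty e^{-\lambda(s-t)}\hat g(s)\ud s$, and $\int_T^\infty|f|\ud t\lesssim M(T)$. It follows from \eqref{eq:low} that
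\[
 |\hat\phi(2T,\xi)|\leq e^{-\lambda T}|\hat\phi(T,\xi)|+\int_T^{2T}|f|\ud t\lesssim M(T),
\]
uniformly for $|\xi|<1$. Combining this with \eqref{eq:high}, we get $n(2T)\lesssim M(T)\lesssim\mu(T)^3/T$. Since $\mu$ is non-increasing, there is a constant $K$ such that
\[
 \mu(2T)\leq K^2\mu(T)^3\qquad\text{for all }T\geq t_0 .
\]
Choose $T_1$ with $K\mu(T_1)\leq e^{-1}$. Then $K\mu(2^jT_1)\leq e^{-3^j}$ for all $j\geq0$. For large $j$ this contradicts \eqref{eq:lower}.
\end{proof}

\section{Energy estimates on hyperboloids}\label{sec:energy}

\subsection{Departure from the symmetric state}\label{subsec:sign}

\begin{proposition}\label{prop:sign}
If $\phi\not\equiv0$, then there are $\tau_1\geq t_0$ and $y_0\in\bbH^d$ such that $\calE(\tau_1)<\frac14$.
\end{proposition}

The weight $h$ is symmetric in $y$ and $y_0$, and $\varrho-\frac14$ is integrable on $\bbH^d$. Hence the integral of $\calE(\tau)-\frac14$ over all centers $y_0$ equals $\tau^{-d}\eps(\tau)$. It therefore suffices to show that $\eps$ takes a negative value. We suppose instead that
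\begin{equation}\label{eq:pos}
 \eps(\tau)\geq0\qquad\text{for all }\tau\geq t_0 .
\end{equation}
We will use twice that a non-negative $C^1$ function $G$ on a half-line satisfies $\limsup_{\tau\to\infty}G'\geq0$.

\begin{lemma}\label{lem:epszero}
Under the assumption \eqref{eq:pos} we have $\eps(\tau)\to0$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Let $\gamma=\frac d4$ and $H_1:=\tau^\gamma\eps+\frac d6\tau^{\gamma-1}m'$. By \eqref{eq:epsdef}--\eqref{eq:err},
\begin{align*}
 \tau^{1-\gamma}H_1'&=\frac{5d}4\eps-dk_1-k_2+\frac d3(k_1-k_2+m-q)+O\Bigl(\frac{m+k_1}\tau\Bigr)\\
 &=-\frac d{24}k_1-\Bigl(1-\frac{7d}{24}\Bigr)k_2-\frac{7d}{24}m-\frac d{48}q+O\Bigl(\frac{m+k_1}\tau\Bigr).
\end{align*}
For large $\tau$ this is at most $-\frac1{50}(k_1+k_2+m+q)$. By \eqref{eq:pos} and $\gamma<1$, we have $\limsup H_1\geq0$. Hence $H_1$ is bounded below, and $\int^\infty\tau^{\gamma-1}\eps\ud\tau<\infty$. By \eqref{eq:eps}, the function $\tau^{-d}\eps$ is non-increasing. Thus $\tau^\gamma\eps(\tau)\lesssim\int_{\tau/2}^\tau\sigma^{\gamma-1}\eps(\sigma)\ud\sigma\to0$.
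\end{proof}

The next lemma is only needed when the cubic nonlinearity is not conformally invariant.

\begin{lemma}\label{lem:quartic}
Let $d\leq2$ and assume \eqref{eq:pos}. There is a smooth function $\Theta\geq0$ on $[0,\infty)$ such that, for all large $\tau$,
\[
 q\leq\frac32m-\frac13\frac{\mathrm d^2}{\mathrm d\tau^2}\Theta(m).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:epsdef},
\begin{equation}\label{eq:balance}
 k_1+k_2+\frac12q=2\eps+m .
\end{equation}
We have $\|f\|_{L^\infty}^2\leq\|f\|_{L^2}\|f'\|_{L^2}$ on $\bbH^1$. On $\bbH^2$, the isoperimetric inequality gives Ladyzhenskaya's inequality $\|f\|_{L^4}^4\lesssim\|f\|_{L^2}^2\|\nabla_{\bbH}f\|_{L^2}^2$. In both cases, $q\lesssim m(m+k_2)\lesssim m(m+\eps)$. By Lemma~\ref{lem:epszero}, there is $\delta>0$ such that
\begin{equation}\label{eq:small}
 q\leq m\qquad\text{if $\tau$ is large and }m\leq\delta .
\end{equation}
On the other hand, eliminating $k_1$ from \eqref{eq:vir} by means of \eqref{eq:balance} gives
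\begin{equation}\label{eq:large}
 q\leq\frac43(m+\eps)-\frac13m''+\frac23\mathcal R .
\end{equation}
Choose a smooth non-decreasing function $\theta$ with $\theta=0$ near $0$, $\theta=1$ on $[\delta,\infty)$, and $z\theta'(z)\leq\frac1{100}$. Set $\Theta(z):=\int_0^z\theta$. When $m(\tau)$ lies in the support of $\theta$, it is bounded below. At such times, \eqref{eq:err} and \eqref{eq:balance} show that $\eps=o(m)$, $\mathcal R=o(m)$ and $(m')^2\leq5m^2$ as $\tau\to\infty$. We multiply \eqref{eq:large} by $\theta(m)$ and use $\theta(m)m''=(\Theta(m))''-\theta'(m)(m')^2$ to find
\[
 \theta(m)q\leq\Bigl(\frac43+o(1)\Bigr)\theta(m)m+\frac m{60}-\frac13(\Theta(m))'' .
\]
By \eqref{eq:small}, $(1-\theta(m))q\leq(1-\theta(m))m$. The sum of the last two inequalities gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sign}]
Assume \eqref{eq:pos}. By \eqref{eq:epsdef}--\eqref{eq:vir}, the terms $k_1$ and $k_2$ cancel in the identity
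\[
 \Bigl(\tau\eps+\frac{d-1}4m'\Bigr)'=-m+\frac{3-d}4q+\frac{d-1}2\mathcal R .
\]
Let $H_2:=\tau\eps+G'$, where $G:=\frac{d-1}4m+\frac{3-d}{12}\Theta(m)\geq0$ and the second summand is absent for $d=3$. By Lemma~\ref{lem:quartic}, \eqref{eq:err} and $k_1\leq2\eps+m$, we have for large $\tau$ that
\[
 H_2'\leq-\frac14m+|\mathcal R|\leq-\frac18m+\frac C{\tau^2} .
\]
Since $\limsup H_2\geq0$, it follows that $\int^\infty m\ud\tau<\infty$.

This integral is the space-time integral of $|\phi|^2$ over $\{\tau\geq t_0\}$. The rest of the support of $\phi$ in $\{t\geq t_0\}$ is bounded. Proposition~\ref{prop:rigid} now gives $\phi\equiv0$, contrary to the hypothesis.
\end{proof}

\subsection{Decay of the weighted energy}\label{subsec:decay}

\begin{proposition}\label{prop:decay}
There is $\kappa_0=\kappa_0(d)\in(0,1)$ with the following property. If $\calE(\tau_1)<\frac14$ for some $\tau_1\geq t_0$, then $\calE(\tau)=O(\tau^{-\kappa_0})$ as $\tau\to\infty$.
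\end{proposition}

We assume $\calE(\tau_1)<\frac14$ throughout this subsection. Here the constants implicit in $\lesssim$ and $\simeq$ depend only on $d$.

Let $\calB\subset\R^{1+d}$ be the Euclidean ball of radius $\frac14$ about $X_0=(1,0)$, and fix $\calB'$ and $\chi$ as in Lemma~\ref{lem:const}. A point $\sigma y\in\calB$ with $y\in\bbH^d$ satisfies $\frac12\leq\sigma\leq2$ and $\dist(y,X_0)\leq1$. For $y\in\bbH^d$, let $\Lambda_y$ be a Lorentz transformation with $\Lambda_yX_0=y$. For $L\geq2\tau_1$ we define
\begin{align*}
 p_L(y)&:=\int W\bigl(\phi(L\Lambda_yX)\bigr)\chi(X)\ud X,\\
 \delta_L(y)&:=\int_{L/2}^{2L}\int_{\dist(y',y)\leq1}\bigl(|\partial_\tau\phi|^2+|D\phi|^2\bigr)\ud y'\,\frac{\mathrm d\tau}\tau,\\
 \mathcal D_L&:=\calE(L/2)-\calE(2L).
\end{align*}
As $\chi$ is invariant under spatial rotations, $p_L(y)$ does not depend on the choice of $\Lambda_y$. The weight $h$ varies by a bounded factor on balls of fixed radius. Lemma~\ref{lem:mono} therefore implies
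\begin{equation}\label{eq:diss}
 \int h\,\delta_L\ud y+\sup_{\dist(y,y_0)\leq1}\delta_L(y)\lesssim\mathcal D_L,\qquad\lim_{L\to\infty}\mathcal D_L=0 .
\end{equation}
By Lorentz invariance, the rescaled field $\varphi(X):=\phi(L\Lambda_yX)$ satisfies
\begin{equation}\label{eq:resc}
 L^{-2}\Box\varphi=(1-|\varphi|^2)\varphi,\qquad L^{-2}\int_{\calB}|\nabla_X\varphi|^2\ud X\lesssim\delta_L(y),
\end{equation}
where $\Box$ is the wave operator in $X$. By \eqref{eq:pressure},
\begin{equation}\label{eq:rescS}
 \nabla_X\bigl(W(\varphi)\bigr)=\Div_XS,\qquad\|S\|_{L^1(\calB)}\lesssim\delta_L(y).
\end{equation}

We first show that a single local average controls the weighted energy.

\begin{lemma}\label{lem:poinc}
We have $\calE(2L)\lesssim p_L(y_0)+\mathcal D_L$.
\end{lemma}

\begin{proof}
The derivative of $p_L$ at $y$ in a unit direction equals $\int\chi\,Y\cdot\nabla_X(W(\varphi))\ud X$, where $Y$ generates a boost in a unit spatial direction. By \eqref{eq:rescS}, $|\nabla_{\bbH}p_L|\lesssim\delta_L$. We integrate this bound along the geodesics from $y_0$ and use
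\[
 \int_\eta^\infty e^{-ds}\sinh^{d-1}s\ud s\lesssim e^{-\eta}.
\]
In polar coordinates $(\eta,\vartheta)$ about $y_0$ we obtain
\[
 \int h\,|p_L-p_L(y_0)|\ud y\lesssim\int_{\mathbb S^{d-1}}\int_0^\infty\delta_L(\eta,\vartheta)e^{-\eta}\ud\eta\ud\vartheta\lesssim\mathcal D_L .
\]
The last step follows from \eqref{eq:diss}, since $e^{-\eta}\simeq e^{-d\eta}\sinh^{d-1}\eta$ for $\eta\geq1$.

Next, $\bar\chi(\sigma):=\sigma^d\int\chi(\sigma y)\ud y$ is a probability density on $[\frac12,2]$. The kernel $\chi(\sigma\Lambda_y^{-1}y')$ depends only on $\sigma$ and $\dist(y,y')$, and it vanishes if this distance exceeds one. By Fubini's theorem,
\[
 \int h\,p_L\ud y\simeq\int\bar\chi(\sigma)\int h(y')W\bigl(\phi(L\sigma y')\bigr)\ud y'\ud\sigma .
\]
By Lemma~\ref{lem:mono}, $\calE(2L)\leq\int\bar\chi(\sigma)\calE(L\sigma)\ud\sigma\lesssim\int h\,p_L\ud y+\mathcal D_L$. This proves the lemma.
\end{proof}

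\begin{lemma}\label{lem:phase}
For all sufficiently large $L$ we have $p_L(y_0)\lesssim\mathcal D_L+L^{-2}$.
\end{lemma}

\begin{proof}
Let $\varphi(X)=\phi(L\Lambda_{y_0}X)$ and $p=p_L(y_0)$. We first claim that
\begin{equation}\label{eq:limsup}
 \limsup_{L\to\infty}p_L(y_0)\leq\calE(\tau_1)<\frac14 .
\end{equation}
Let $\zeta$ be smooth with compact support in the open forward cone. Then $\zeta-(\int\zeta)\chi$ is the divergence of a smooth vector field with compact support in the cone. By Lemma~\ref{lem:mono}, $L^{-2}|\nabla_X\varphi|^2\to0$ in $L^1_{\mathrm{loc}}$ of the cone. Hence \eqref{eq:pressure} gives
\[
 \int W(\varphi)\zeta\ud X=p\int\zeta\ud X+o(1).
\]
We can choose $\zeta$ with $\int\zeta$ arbitrarily close to $1$ and $0\leq\zeta(\sigma y)\leq\sigma^{-d}h(\Lambda_{y_0}y)\mathbf 1_{[1,2]}(\sigma)$. The left-hand side is then at most $\int_1^2\calE(L\sigma)\ud\sigma\leq\calE(\tau_1)$, and \eqref{eq:limsup} follows.

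Next, the function $G(\varphi):=\log(1+|\varphi|^2)-\frac12|\varphi|^2$ has a bounded Hessian, and its gradient is $\frac{1-|\varphi|^2}{1+|\varphi|^2}\varphi$. By \eqref{eq:resc},
\[
 \frac{4|\varphi|^2}{1+|\varphi|^2}W(\varphi)=L^{-2}\,\Box\bigl(G(\varphi)\bigr)+O\bigl(L^{-2}|\nabla_X\varphi|^2\bigr).
\]
Since $\calE\leq\frac14$ on $[L/2,2L]$, we have $\int_{\calB}|G(\varphi)|\lesssim\int_{\calB}(1+W(\varphi))\lesssim1$. Integrating against $\chi$, we obtain for $0<\eta<\frac14$ that
\begin{equation}\label{eq:away}
 \int_{\{|\varphi|^2\geq\eta\}}\chi\,W(\varphi)\ud X\lesssim\eta^{-1}\bigl(\mathcal D_L+L^{-2}\bigr).
\end{equation}
On the set $\{|\varphi|^2<\eta\}$ we have $\frac14-\frac\eta2<W(\varphi)\leq\frac14$. If $p\leq\frac14-\eta$, then $W(\varphi)-p>\frac\eta2$ on this set. By \eqref{eq:rescS} and Lemma~\ref{lem:const}, its intersection with $\calB'$ then has measure $\lesssim\eta^{-1}\mathcal D_L$. Together with \eqref{eq:away}, this proves the implication
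\begin{equation}\label{eq:dich}
 p\leq\frac14-\eta\quad\Longrightarrow\quad p\lesssim\eta^{-1}\bigl(\mathcal D_L+L^{-2}\bigr).
\end{equation}
By \eqref{eq:limsup}, the premise holds for some fixed $\eta>0$ and all large $L$. Hence $p_L(y_0)\to0$. For large $L$ we may therefore apply \eqref{eq:dich} with $\eta=\frac18$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
By Lemmas~\ref{lem:poinc} and~\ref{lem:phase}, there is $K=K(d)$ such that $\calE(2L)\leq K(\calE(L/2)-\calE(2L)+L^{-2})$ for all large $L$. Thus
\[
 \calE(2L)\leq\frac K{1+K}\,\calE(L/2)+L^{-2}.
\]
Choose $\kappa_0\in(0,1)$ with $\frac K{1+K}<4^{-\kappa_0}$. Iterating this inequality and using the monotonicity of $\calE$, we conclude that $\calE(\tau)=O(\tau^{-\kappa_0})$.
\end{proof}

\section{Pointwise estimates near the light cone}\label{sec:pointwise}

In this section we return to the original time variable and assume the hypotheses of Theorem~\ref{thm:front}. We introduce
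\[
 u:=t-r+R,\qquad v:=t+r-R,\qquad\psi:=r^{\frac{d-1}2}\phi,
\]
and only consider $u\leq\min\{1,R/2\}$. In this region $\psi$ is continuous, vanishes for $u\leq0$, and solves
\begin{equation}\label{eq:null}
 4\partial_u\partial_v\psi=(1+P)\psi,\qquad P:=\frac{(d-1)(3-d)}{4r^2}-|\phi|^2 .
\end{equation}
For $v\geq0$ we have $r\geq\frac12(R+v)$.

Set $\nu:=a/|a|$ and $A:=\frac12R^{\frac{d-1}2}|a|$. The backward light triangle of the point $(u,v)=(u,0)$ has area $u^2/4$. By d'Alembert's formula, $|\psi|\lesssim u^\alpha$ on this triangle for small $u$, and the contribution of the right-hand side of \eqref{eq:null} is $O(u^{\alpha+2})$. It follows that
\begin{equation}\label{eq:edge}
 |\psi(u,0)-Au^\alpha\nu|\leq\epsilon(u)Au^\alpha,
\end{equation}
where $\epsilon$ is non-decreasing and $\epsilon(u)\to0$ as $u\downarrow0$. The solution to $4\partial_u\partial_v\Psi=\Psi$ with $\Psi(u,0)=Au^\alpha$ and $\Psi(0,v)=0$ is
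\[
 \Psi(u,v)=A\,\Gamma(\alpha+1)\,u^\alpha\Bigl(\frac2\sigma\Bigr)^\alpha I_\alpha(\sigma),\qquad\sigma:=\sqrt{uv},
\]
where $I_\alpha$ is the modified Bessel function. It is increasing in both variables. The corresponding size of $\phi$ is
\[
 \Phi(u,v):=\Bigl(\frac{R+v}2\Bigr)^{-\frac{d-1}2}\Psi(u,v).
\]

\begin{proposition}\label{prop:point}
There is $c>0$ such that for all $u>0$ and $v\geq0$ with $u+\Phi(u,v)\leq c$,
\begin{align}
 |\psi(u,v)-\Psi(u,v)\nu|&\lesssim\bigl(\epsilon(u)+u+\Phi(u,v)^2\bigr)\Psi(u,v),\label{eq:point}\\
 \sup_{[0,u]\times[0,v]}|\phi|&\lesssim u+\Phi(u,v).\label{eq:rect}
\end{align}
\end{proposition}

\begin{proof}
We have $\Phi\lesssim u^\alpha$ for $\sigma\leq1$, and $\Phi\simeq u^\beta\sigma^{\frac12-\alpha-d}e^\sigma$ for $\sigma\geq1$. Since $u\ud v=2\sigma\ud\sigma$ at fixed $u$, it follows that
\begin{equation}\label{eq:Phi}
 \sup_{0\leq v'\leq v}\Phi(u,v')\lesssim u+\Phi(u,v),\qquad
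 \frac u{1+\sigma}\int_0^v\Phi(u,v')^2\ud v'\lesssim u+\Phi(u,v)^2 .
\end{equation}
The inequality $I_{\alpha+1}(\sigma)\leq\min\{1,\frac\sigma2\}I_\alpha(\sigma)$ gives $\partial_v\log\Psi\leq u/(1+\sigma)$. Fix $u$, and define
\[
 b(v'):=(R+v')^{-2}+4\Phi(u,v')^2,\qquad B(v'):=\int_0^{v'}b .
\]
By \eqref{eq:Phi}, we have for $0\leq v'\leq v$ that
\begin{equation}\label{eq:shift}
 \Psi\bigl(u,v'+B(v')\bigr)\leq\Psi(u,v')\exp\Bigl(C\bigl(u+\Phi(u,v)^2\bigr)\Bigr).
\end{equation}

Suppose that for some $v_*\leq v$,
\begin{equation}\label{eq:boot}
 \sup_{0\leq u'\leq u}|\psi(u',v')|\leq2\Psi(u,v'),\qquad0\leq v'\leq v_* .
\end{equation}
Then $|P(u',v')|\leq b(v')$ on $[0,u]\times[0,v_*]$. We iterate the integral equation
\[
 \psi(u',v')=\psi(u',0)+\frac14\int_0^{u'}\int_0^{v'}(1+P)\psi
\]
and majorize the resulting series term by term, using \eqref{eq:edge}. With the datum $A(u')^\alpha$ and with $b$ in place of $P$, the series sums to $\Psi(u',v'+B(v'))$. Therefore,
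\begin{equation}\label{eq:major}
 |\psi(u',v')-\Psi(u',v')\nu|\leq(1+\epsilon(u))\,\Psi\bigl(u',v'+B(v')\bigr)-\Psi(u',v')
\end{equation}
on $[0,u]\times[0,v_*]$. If $c$ is small, then \eqref{eq:shift} and \eqref{eq:major} improve the constant in \eqref{eq:boot} to $\frac32$. By continuity, \eqref{eq:boot} holds with $v_*=v$. Now \eqref{eq:point} follows from \eqref{eq:shift} and \eqref{eq:major}, while \eqref{eq:rect} follows from \eqref{eq:Phi} and \eqref{eq:boot}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:front}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the translated time of Section~\ref{sec:setup}. By Propositions~\ref{prop:sign} and~\ref{prop:decay}, there is a center $y_0$ for which $\calE(\tau)\lesssim\tau^{-\kappa_0}$. It remains to pass from hyperboloids to slices of constant time.

Let $\kappa:=\kappa_0/7$. For large $T$, set $\sigma:=\frac13T^{-\kappa}$ and
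\[
 \Omega:=\bigl\{(1-\sigma)T\leq t\leq T,\ |x|\leq(1-3\sigma)T+(T-t)\bigr\}.
\]
On $\Omega$ we have $t-|x|\geq\sigma T$, and hence $\sigma T\leq\tau\leq T$. The distance $\eta=\dist(y,X_0)$ satisfies $\exp(\eta)=(t+|x|)/\tau\leq2/\sigma$. It follows that $e\lesssim\sigma^{-2}\varrho$ and $h\gtrsim\sigma^d$ on $\Omega$. Consequently,
\[
 \iint_\Omega e\ud x\ud t\lesssim\sigma^{-2-d}\int_{\sigma T}^T\tau^d\calE(\tau)\ud\tau\lesssim\sigma^{-5}T^{d+1-\kappa_0}.
\]
Since $|J|\leq e$, the first identity in \eqref{eq:cons} shows that the integral of $e$ over the time slices of $\Omega$ is non-increasing in $t$. Thus
\[
 \int_{|x|\leq T-T^{1-\kappa}}e(T,x)\ud x\leq\frac1{\sigma T}\iint_\Omega e\ud x\ud t\lesssim\sigma^{-6}T^{d-\kappa_0}\lesssim T^{d-\kappa}.
\]
The function $T-T^{1-\kappa}$ is increasing for $T\geq1$, so the estimate persists when we undo the time translation. On bounded time intervals it is trivial. This proves \eqref{eq:main}.

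In the original time variable, energy conservation gives
\[
 \int_{|x|\leq t+R}e\ud x=E+\frac{\omega_d}4(t+R)^d .
\]
Together with \eqref{eq:main}, this implies \eqref{eq:shell}. Finally, the shell in \eqref{eq:shell} has volume $O(t^{d-\kappa})$ and energy $O(t^d)$, whereas the ball it surrounds has volume $O(t^d)$ and energy $O(t^{d-\kappa})$. The Cauchy-Schwarz inequality on each of the two sets gives \eqref{eq:L1}. \qed

\subsection{Proof of Theorem~\ref{thm:front}}

We regard $t$ as a large parameter and write $\ell=\ell(t)$. We pass to the boosted coordinates $(s,y)\in\R^2$ defined by
\[
 u=\frac{\ell^2}{2t}+\frac\ell{2t}(s-y),\qquad v=2t+\frac{2t}\ell(s+y),
\]
in which $4\partial_u\partial_v=\partial_s^2-\partial_y^2$. As $t\to\infty$, we have locally uniformly in $(s,y)$ that
\[
 u=(1+o(1))\frac{\ell^2}{2t},\qquad r=(1+o(1))t,\qquad\sqrt{uv}=\ell+s+o(1).
\]
The asymptotics $I_\alpha(\sigma)\sim e^\sigma/\sqrt{2\pi\sigma}$ and the definition of $\ell$ give
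\begin{equation}\label{eq:Philim}
 \Phi=(1+o(1))\frac{A\,\Gamma(\alpha+1)}{\sqrt{2\pi}}\,t^{-\beta}\ell^{\alpha-\frac12}e^{\ell+s}\longrightarrow2\sqrt2\,e^s .
\end{equation}

Let $w:=t^{-\frac{d-1}2}\psi-Q(s)\nu$. We claim that $w\to0$ locally uniformly. Fix $s_2>0$ and a large negative number $s_1$. For $s\leq s_2$, let $\omega(s)$ be the supremum of $|w|$ over the set
\[
 \{(s',y):s_1-1\leq s'\leq s,\ |y|\leq s_2-s'\}.
\]
Below, constants are independent of $s_1$ and $s_2$, and $o(1)$ refers to $t\to\infty$ with $s_1$ and $s_2$ fixed. Since $|Q(s)-2\sqrt2e^s|\lesssim e^{3s}$, we infer from \eqref{eq:point} and \eqref{eq:Philim} that
\begin{equation}\label{eq:start}
 \omega(s_1)\leq Ce^{3s_1}+o(1).
\end{equation}
The map $\phi\mapsto\phi-|\phi|^2\phi$ has Lipschitz constant less than $6$ on $\{|\phi|\leq\frac32\}$. By \eqref{eq:null}, the function $\mathcal N:=(\partial_s^2-\partial_y^2)w$ therefore satisfies $|\mathcal N|\leq6|w|+o(1)$ as long as $|w|\leq\frac32-\sqrt2$. For $s'<s$, d'Alembert's formula can be written as
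\begin{align*}
 w(s,y)={}&\sum_\pm w\bigl(s',y\pm(s-s')\bigr)+\frac12\frac{\mathrm d}{\mathrm ds'}\int_{|y'-y|\leq s-s'}w(s',y')\ud y'\\
 &+\frac12\int_{s'}^s\int_{|y'-y|\leq s-s''}\mathcal N(s'',y')\ud y'\ud s''.
\end{align*}
Averaging over $s'\in[s_1-1,s_1]$ removes the derivative. As long as $\omega(s)\leq\frac32-\sqrt2$, we obtain for $s\geq s_1$ that
\[
 \omega(s)\leq C(1+s-s_1)\,\omega(s_1)+6\int_{s_1}^s(s-s')\,\omega(s')\ud s'+o(1).
\]
By Gronwall's inequality and \eqref{eq:start},
\[
 \omega(s)\leq Ce^{\sqrt6\,s_2}e^{(3-\sqrt6)s_1}+o(1).
\]
Since $3>\sqrt6$, a continuity argument shows that this bound holds up to $s=s_2$, provided that $s_1$ is sufficiently negative and $t$ is large. Letting first $t\to\infty$ and then $s_1\to-\infty$ proves the claim, because $s_2$ was arbitrary.

The point in \eqref{eq:front} has $u=(\ell+z)^2/(2t)$ and $v=2t-u$. For bounded $z$ it corresponds to $(s,y)=(z,-z)+o(1)$. Hence the convergence in \eqref{eq:front} holds uniformly on every compact interval $[z_1,z_0]$. For $-\ell\leq z\leq z_1$, we apply \eqref{eq:rect} with $u=(\ell+z_1)^2/(2t)$ and $v=2t$. By \eqref{eq:Philim}, this gives $|\phi|\lesssim e^{z_1}+o(1)$ whenever $z_1$ is sufficiently negative. Also $Q(z)\lesssim e^{z_1}$ in this range. Letting $z_1\to-\infty$ completes the proof. \qed

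\end{document}
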